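\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Le}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\Su}{\operatorname{Susp}}

\begin{document}

\title{\bf Free Subgroups of Groups Acting on $CAT(0)$ Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\small {\bf Abstract.}
We study the Tits alternative for a group $G$ acting properly and cocompactly on a
$CAT(0)$ space $X$ of any dimension. We do not prove it in general. We show that a
counterexample must have a very special limit set: this contains a closed set in which
the generic pair of points is at Tits distance exactly $\pi$, is joined by no geodesic
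of $X$, and has an equator of radius at most $\pi/2$. In particular the alternative holds
whenever points at Tits distance $\pi$ are joined by geodesics. We also show that
a single suitable pair of antipodes forces $G$ to contain a free group of rank two.
No periodic geodesic or flat is needed.}

\section{Introduction}

We study free subgroups of a group $G$ that acts properly and cocompactly by isometries
on a proper $CAT(0)$ space $X$. We say $G$ satisfies the \emph{Tits alternative} if each of
its subgroups is virtually abelian or contains a free group of rank two.

The alternative is known for symmetric spaces (\cite{T}), cube complexes
(\cite{SW}, \cite{CS}) and $2$-complexes (\cite{OP}); see \cite{JW} for visibility spaces.
For general $X$, amenable subgroups are virtually abelian by Adams and Ballmann (\cite{AB}),
and torsion subgroups are finite by Hou, Izeki, Ji, Karlsson and Wu (\cite{HIJKW}).
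Even the existence of a free subgroup in a non-virtually abelian $G$ is open in general,
although it is known for manifolds (\cite{BE}).

The general ping-pong criteria of Ballmann (\cite{B}), Ruane (\cite{Ru}) and Karlsson (\cite{Ka})
need points at Tits distance greater than $\pi$. Xie (\cite{X}) treated the borderline
distance $\pi$ in square complexes. He proved that two hyperbolic isometries whose endpoints are
pairwise joined by geodesics generate a group containing a free group of rank two, and he asked
whether this is true in every $CAT(0)$ space. The difficulty is that each step of ping-pong may lose
a small angle, and the losses add up.

This paper does not settle the Tits alternative, nor Xie's question. It gives free subgroup
criteria that work at distance $\pi$ in every dimension, and it describes the configuration
they leave open.

Let $\angle=\min\{d_T,\pi\}$ be the angular metric on $\p X$, and $B(\xi,r)$ its closed balls.
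Two points $\xi,\eta$ are \emph{antipodes} if $\angle(\xi,\eta)=\pi$. For antipodes set
$$\Su(\xi,\eta)=\{y\in\p X:\angle(y,\xi)+\angle(y,\eta)=\pi\}.$$
If a geodesic joins $\xi$ and $\eta$, this is the boundary of its parallel set.
For any $\xi,\eta$ the \emph{equator} is $E(\xi,\eta)=B(\xi,\pi/2)\cap B(\eta,\pi/2)$.
A \emph{center} of the equator is a point $c\in E(\xi,\eta)$ with $E(\xi,\eta)\subset B(c,\pi/2)$.
For instance, the equator of a line in a flat has no center within the boundary of that flat,
while the equator of the edge of a flat half-plane has one. Our main result is the following.

\begin{Th}\label{main}
Let $G$ act properly and cocompactly on $X$. Suppose $H<G$ is not virtually abelian and
contains no free group of rank two. Then there are a finitely generated subgroup $\Gamma<H$ and
a nonempty closed $\Gamma$-invariant subset $L$ of its limit set with the following properties.
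\begin{enumerate}
\item[(i)] For all $\xi,\eta\in L$ and $t\in[0,\pi]$ there is $y\in L$ with
$\angle(y,\xi)\le t$ and $\angle(y,\eta)\le\pi-t$.
\item[(ii)] Let $K\subset\p X$ be any nonempty closed $\Gamma$-invariant set such that
$s=\pi-\sup\{\angle(y,\eta):y\in K,\ \eta\in L\}$ is less than $\pi/2$.
Then for all antipodes $\xi,\eta\in L$ the function $\angle(\cdot,\xi)$ takes every value
in $[s,\pi-s]$ on $K\cap\Su(\xi,\eta)$.
\item[(iii)] For a residual set of pairs $(\xi,\eta)\in L\times L$ we have $d_T(\xi,\eta)=\pi$,
no geodesic of $X$ has $\xi$ and $\eta$ as endpoints, and $E(\xi,\eta)$ has a center.
\end{enumerate}
\end{Th}

Thus one missing angle, for one pair of antipodes in $L$, produces a free subgroup.
The theorem gives two conditions on the boundary that imply the alternative for all subgroups.

\begin{Cor}\label{visible}
Suppose that any two points of $\p X$ at Tits distance $\pi$ either are the endpoints of a geodesic
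or have an equator without center. Then $G$ satisfies the Tits alternative.
\end{Cor}

\begin{Cor}\label{angles}
Suppose there is a closed $G$-invariant set $K\subset\p X$ such that, for every $\eta\in\p X$,
the set $\{\angle(y,\eta):y\in K\}$ has empty interior and contains a number less than $\pi/2$.
Then $G$ satisfies the Tits alternative.
\end{Cor}

For $G$ itself we can use any antipode in $\p X$. A closed invariant set $M\subset\p X$ is
\emph{proximal} if it has more than one point and every finite subset of $M$ can be moved into every
nonempty open subset of $M$ by an element of $G$. Such a set is minimal. It exists
whenever $G$ is not virtually abelian (Proposition \ref{exist}).

\vspace{3mm}
\noindent
{\bf Theorem \ref{oneline}.}
\emph{Let a group $G$ act cocompactly by isometries on a proper $CAT(0)$ space $X$, and let
$M\subset\p X$ be proximal. Suppose some $z\in M$ has an antipode $\zeta\in\p X$ such that $z$ is
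isolated in $M\cap\Su(z,\zeta)$ for the Tits metric. Then $G$ contains a free group of rank two.}
\vspace{3mm}

The action need not be proper here, and $\zeta$ need not lie in $M$.

\begin{Cor}\label{separable}
Let $G$ act properly and cocompactly on $X$. Suppose every nonempty subset of $\p X$ has a
nonempty relatively open subset that is separable, both in the Tits topology.
Then $G$ is virtually abelian or contains a free group of rank two.
\end{Cor}

Several tools are borrowed. Dual points go back to Chen and Eberlein (\cite{CE}), and
$\pi$-convergence to Karlsson (\cite{Ka}) and Papasoglu and Swenson (\cite{PS}).
Minimal sets were used for such questions by Ballmann and Buyalo (\cite{BB}), Xie (\cite{X}) and
Ricks (\cite{Ri}). The use of the enveloping semigroup, of incompressible sets and of limits along
flats of maximal dimension is due to Guralnik and Swenson (\cite{GS}). Comparing two independent
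random walks is standard since \cite{Kai}; see also \cite{HIJKW}. The elements $qhq^{-1}$ in
Section \ref{whole} imitate the construction of very contracting projective maps in \cite{BG}.
What we add is a Baire category argument: if an angle is missing for one pair of antipodes,
then it is missing as seen from a generic point, and the losses in ping-pong cannot cross it.

The paper is organized as follows. Section \ref{pre} recalls facts about the boundary.
Section \ref{crit} proves the basic criterion, and Section \ref{sub} deduces Theorem \ref{main} and
its corollaries. Proximal sets are constructed in Section \ref{prox}.
Theorem \ref{oneline} and Corollary \ref{separable} are proved in Section \ref{whole}.

\section{Preliminaries}\label{pre}

Throughout, $X$ is a proper $CAT(0)$ space with base point $o$. General references are \cite{B} and \cite{BH}.

\subsection{The Ideal Boundary}

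Topological terms refer to the cone topology unless the Tits metric is named.
We fix a metric $\rho$ inducing the cone topology on the compact space $\ol X=X\cup\p X$.

The space $(\p X,\angle)$ is a complete $CAT(1)$ space. In particular a ball of radius $\pi/2$
contains the geodesic between any two of its points at distance less than $\pi$.
The function $\angle$ is lower semicontinuous on $\p X\times\p X$. Hence the balls $B(\xi,r)$ are compact,
they shrink to $\xi$ as $r\to0$, and antipodal pairs form a $G_\delta$ set.

Let $\gamma_\xi$ be the ray from $o$ to $\xi$, and $b_y$ the Busemann function of $y$ with $b_y(o)=0$.
The value $b_y(x)$ is continuous in $(y,x)$ and convex in $x$. We have (\cite[II.9.8]{BH}, \cite{KLM})
\begin{equation}\label{slope}
\lim_{R\to\infty}\frac{b_y(\gamma_\xi(R))}{R}=-\cos\angle(y,\xi),\quad
\lim_{R\to\infty}\frac{d(\gamma_\xi(R),\gamma_\eta(R))}{R}=2\sin\frac{\angle(\xi,\eta)}2 .
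\end{equation}

\subsection{Dual Points}

Let $\Gamma$ be a group of isometries of $X$. A sequence $g_k\in\Gamma$ \emph{goes from $\eta$ to $\xi$}
if $g_k^{-1}o\to\eta$ and $g_ko\to\xi$. If such a sequence exists, $\eta$ and $\xi$ are \emph{dual}.
Duality is a symmetric, closed, $\Gamma\times\Gamma$-invariant relation on $\p X$.
The next lemma is $\pi$-convergence (\cite{Ka}, \cite{PS}). We include a proof since our actions need not be proper.

\begin{Le}\label{pi}
Let $g_k$ go from $\eta$ to $\xi$. If $y_k\to y$ and $g_ky_k\to y'$ in $\p X$, then
$\angle(y',\xi)\le\pi-\angle(y,\eta)$.

Consequently, let $K\subset\p X$ be closed and invariant, and let $A\subset K$ be compact with
$\angle(\cdot,\eta)\ge\pi-\theta$ on $A$. Then $g_kA$ eventually lies in any given neighborhood of
$K\cap B(\xi,\theta)$.
\end{Le}

\begin{proof}
Put $l_k=d(o,g_ko)$ and fix $R>0$. Convexity along the segments from $o$ to $g_k^{-1}o$ and to $g_ko$ gives
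$$\liminf\frac{b_{y_k}(g_k^{-1}o)}{l_k}\ge\frac{b_y(\gamma_\eta(R))}R,\qquad
\frac{b_{y'}(\gamma_\xi(R))}R\le\liminf\frac{b_{g_ky_k}(g_ko)}{l_k}.$$
Since $b_{g_ky_k}(g_ko)=-b_{y_k}(g_k^{-1}o)$, we get $b_{y'}(\gamma_\xi(R))\le-b_y(\gamma_\eta(R))$.
Divide by $R$ and apply (\ref{slope}). The second statement follows by compactness.
\end{proof}

\subsection{Dimension and Centers}

Suppose $X$ is noncompact and has a cocompact group of isometries. By Kleiner (\cite[Theorem C]{Kl}),
the dimensions of flats in $X$ have a maximum $n$, and the Tits boundary has geometric dimension $n-1$.
We use two results of Balser and Lytchak (\cite{BL}) on a $CAT(1)$ space $Z$ of finite dimension $m$.
\begin{itemize}
\item If $S\subset Z$ is a round unit $m$-sphere, every point of $Z$ has an antipode in $S$.
\item If $Z$ is complete, a nonempty subset of diameter at most $\pi/2$ has circumradius less than $\pi/2$.
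\end{itemize}
In a complete $CAT(1)$ space, a set of circumradius less than $\pi/2$ has a unique circumcenter (\cite[II.2.7]{BH}).

\begin{Le}\label{extend}
Let $S\subset\p X$ be the boundary of an $n$-flat, $u\in S$ and $y\in\p X$. Then $y$ has an antipode $a\in S$
with $\angle(u,a)=\pi-\angle(y,u)$.
\end{Le}

\begin{proof}
This is clear if $\angle(y,u)$ is $0$ or $\pi$. Otherwise $n\ge2$. The space of directions at $u$ has
dimension at most $n-2$ and contains the round $(n-2)$-sphere of directions tangent to $S$.
So the direction of $uy$ has an antipode tangent to $S$. Extend $yu$ in that direction along a great
circle of $S$ to total length $\pi$. A local geodesic of length $\pi$ in a $CAT(1)$ space is minimizing.
\end{proof}

\section{Free Subgroups}\label{crit}

In this section $\Gamma$ is any group of isometries of $X$.

\subsection{Recurrent Points}

\begin{Le}\label{rec}
Let $N\subset\p X$ be closed and invariant. Let $\zeta\in N$, and let $z$ be an antipode of $\zeta$ that is
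dual to every point of $N$. Then a residual set of points $\eta\in N$ has the following two properties.
\begin{enumerate}
\item[(i)] Some sequence $g_k$ goes from $\eta$ to $z$ and satisfies $g_k\eta\to\zeta$.
\item[(ii)] If $K\subset\p X$ is closed and invariant and $y\in K$, then some $y'\in K\cap\Su(z,\zeta)$
satisfies $\angle(y',\zeta)=\angle(y,\eta)$.
\end{enumerate}
\end{Le}

\begin{proof}
Let $R_j$ be the set of $\eta\in N$ for which there is $g\in\Gamma$ such that
$\rho(g^{-1}o,\eta)$, $\rho(go,z)$ and $\rho(g\eta,\zeta)$ are all less than $1/j$. It is open in $N$.

Given $\eta_1\in N$, let $h_k$ go from $z$ to $\eta_1$. Lemma \ref{pi} gives $h_k\zeta\to\eta_1$.
For large $k$ the element $g=h_k^{-1}$ shows that $h_k\zeta\in R_j$. So $R_j$ is dense,
and (i) holds on $\bigcap_jR_j$.

For (ii) let $y'$ be an accumulation point of $g_ky$. Lower semicontinuity gives
$\angle(y',\zeta)\le\angle(y,\eta)$, and Lemma \ref{pi} gives $\angle(y',z)\le\pi-\angle(y,\eta)$.
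Both are equalities because $\angle(z,\zeta)=\pi$.
\end{proof}

\subsection{Free Subgroup Criterion}

\begin{Th}\label{criterion}
Let $L\subset\p X$ be a nonempty closed invariant set. Assume that any two points of $L$ are dual,
and that antipodal pairs are dense in $L\times L$. Let $K\subset\p X$ be nonempty, closed and invariant, with
$$s=\pi-\sup\{\angle(y,\eta):y\in K,\ \eta\in L\}<\pi/2.$$
If $\Gamma$ contains no free group of rank two, then for all $\xi,\eta\in L$ and $t\in[s,\pi-s]$
there is $y\in K$ with $\angle(y,\xi)\le t$ and $\angle(y,\eta)\le\pi-t$.
\end{Th}

\begin{proof}
The set of triples $(\xi,\eta,t)$ for which such a point $y$ exists is closed. It is also invariant under
$(\xi,\eta,t)\mapsto(\eta,\xi,\pi-t)$. So if the conclusion fails, it fails for some
$t\in(s,\pi/2)$ and some antipodal pair $(z,\zeta)\in L\times L$.
By Lemma \ref{rec} there is then a residual set of $\eta\in L$ such that
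\begin{equation}\label{gap}
\angle(y,\eta)\ne\pi-t\quad\text{for all }y\in K.
\end{equation}
Antipodal pairs form a dense $G_\delta$ in $L\times L$. Baire's theorem in $L^4$ therefore provides
pairwise antipodal points $\eta_1,\dots,\eta_4$ that satisfy (\ref{gap}). Put
$$A_i=K\cap B(\eta_i,t),\qquad O_i=\{y\in K:\angle(y,\eta_i)>\pi-t\}.$$
The sets $A_i$ are compact, and they are disjoint since $t<\pi/2$. They are nonempty by duality and
Lemma \ref{pi}, since $t>s$. The sets $O_i$ are open in $K$.

For $i\ne j$ the triangle inequality gives $\angle(\cdot,\eta_i)\ge\pi-t$ on $A_j$.
By (\ref{gap}) the inequality is strict, so $A_j\subset O_i$. Hence there are disjoint compact
neighborhoods $W_j$ of $A_j$ in $K$ with $W_j\subset O_i$ for all $i\ne j$.

Take a sequence going from $\eta_1$ to $\eta_2$ and one going from $\eta_3$ to $\eta_4$.
By Lemma \ref{pi}, sufficiently late terms $a$ and $b$ of these sequences satisfy
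\begin{align*}
a(W_2\cup W_3\cup W_4)&\subset W_2,& a^{-1}(W_1\cup W_3\cup W_4)&\subset W_1,\\
b(W_1\cup W_2\cup W_4)&\subset W_4,& b^{-1}(W_1\cup W_2\cup W_3)&\subset W_3.
\end{align*}
So $a^m(W_3\cup W_4)\subset W_1\cup W_2$ and $b^m(W_1\cup W_2)\subset W_3\cup W_4$ for all $m\ne0$.
By the ping-pong lemma, $a$ and $b$ generate a free group of rank two, a contradiction.
\end{proof}

\section{Subgroups of Cocompact Groups}\label{sub}

Now let $G$ act properly and cocompactly on $X$.

\subsection{Limit Points of Random Walks}\label{walk}

Let $\Gamma<G$ be finitely generated and nonamenable. Let $\mu$ be the uniform measure on a finite symmetric
generating set, and let $w_n=s_1\cdots s_n$ be the random walk with independent steps of law $\mu$.
By the subadditive ergodic theorem, $d(o,w_no)/n$ converges almost surely to a constant $\ell$.

By Kesten's theorem $\max_g\mathbb P(w_n=g)$ decays exponentially. The number of $g\in G$ with $d(o,go)\le R$
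grows at most exponentially in $R$. Hence $\ell>0$. The theorem of Karlsson and Margulis (\cite{KM})
now says that almost surely there is $\xi\in\p X$ with
\begin{equation}\label{track}
d(w_no,\gamma_\xi(\ell n))/n\to0.
\end{equation}
Let $\nu$ be the law of $\xi$, and $L$ its support. Since $\nu=\sum_g\mu(g)g\nu$, the set $L$ is
$\Gamma$-invariant. It lies in the limit set of $\Gamma$.

\begin{Le}\label{L}
Antipodal pairs are dense in $L\times L$, and any two points of $L$ are dual for $\Gamma$.
\end{Le}

\begin{proof}
Let $w_n'$ be an independent copy of the walk, with limit $\xi'$. Then $w_n^{-1}w_n'$ has the law of $w_{2n}$,
so $d(w_no,w_n'o)/n\to2\ell$ in probability. By (\ref{track}) and (\ref{slope}) the same quantity tends
almost surely to $2\ell\sin(\angle(\xi,\xi')/2)$. Thus $\nu\times\nu$-almost every pair is antipodal.

Write $w_{2n}=ab$ with $a=s_1\cdots s_n$ and $b=s_{n+1}\cdots s_{2n}$. The walk converges in $\ol X$,
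so $\rho(w_{2n}o,ao)\to0$ in probability. Applying this to the reversed steps gives
$\rho(w_{2n}^{-1}o,b^{-1}o)\to0$ in probability. As $a$ and $b$ are independent,
the law of $(w_{2n}o,w_{2n}^{-1}o)$ tends to $\nu\times\nu$. So $L\times L$ lies in the closure of
$\{(go,g^{-1}o):g\in\Gamma\}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By \cite{AB} the group $H$ is nonamenable, so it has a finitely generated nonamenable subgroup $\Gamma$.
Let $L$ be as above. By Lemma \ref{L}, Theorem \ref{criterion} applies. It gives (ii), and with $K=L$
and $s=0$ it gives (i).

We prove (iii). By (i) with $t=\pi/2$, all equators of pairs in $L$ are nonempty and any two points of $L$
have Tits distance at most $\pi$. Hence a residual set of pairs has Tits distance exactly $\pi$.

Given $\xi,\eta\in L$, use (i) to choose $y_k\in L$ with
\begin{equation}\label{near}
\angle(y_k,\xi)\le1/k,\qquad\angle(y_k,\eta)\le\pi-1/k.
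\end{equation}
Then $y_k\to\xi$, so non-antipodal pairs are dense in $L\times L$. For $R>0$, the pairs joined by a geodesic
meeting $\ol B(o,R)$ form a closed set of antipodal pairs. This set is therefore nowhere dense in $L\times L$.
Letting $R$ run through the integers shows that a residual set of pairs is joined by no geodesic.

Finally, the map $(\xi,\eta)\mapsto E(\xi,\eta)$ on $L\times L$ has closed graph and nonempty compact values.
By Fort's theorem (\cite{F}) such a map is continuous, for the Hausdorff metric of $\rho$, at a residual set of points.
Let $(\xi,\eta)$ be one of these, and take $y_k$ as in (\ref{near}). Let $c_k$ be the midpoint of the Tits
geodesic $y_k\eta$. Then $c_k\in E(y_k,\eta)$, and after passing to a subsequence $c_k\to c\in E(\xi,\eta)$.

Let $x\in E(\xi,\eta)$. By continuity there are $x_k\in E(y_k,\eta)$ with $x_k\to x$.
The ball $B(x_k,\pi/2)$ contains $y_k$ and $\eta$, which are at distance less than $\pi$.
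So it contains $c_k$. Lower semicontinuity gives $\angle(x,c)\le\pi/2$. Thus $c$ is a center. \qed

\vspace{3mm}

Corollary \ref{visible} is immediate from (iii). For Corollary \ref{angles}, suppose $H$ is a counterexample
and take antipodes $\xi,\eta\in L$. Some $y\in K$ has $\angle(y,\xi)<\pi/2$, and then $\angle(y,\eta)>\pi/2$.
So $s<\pi/2$, and by (ii) the angles between $\xi$ and points of $K$ fill an interval. This contradicts the hypothesis.

\section{Proximal Sets}\label{prox}

\begin{Prop}\label{exist}
If $G$ acts properly and cocompactly on $X$ and is not virtually abelian, then $\p X$ contains a proximal set.
\end{Prop}

The group $G$ is finitely generated and nonamenable. Let $w_n$, $\nu$ and $L$ be as in Section \ref{walk},
with $\Gamma=G$.

\begin{Le}\label{fixed}
If $G$ fixes $e\in\p X$, then $\angle(e,\xi)=\pi/2$ for all $\xi\in L$.
\end{Le}

\begin{proof}
We first find a fixed antipode of $e$. Each generator $g$ has bounded displacement along $\gamma_e$.
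Choose $g_k\in G$ with $g_ko$ at bounded distance from $\gamma_e(k)$. By properness we may pass to a subsequence
along which $g_k^{-1}gg_k$ is constant for each generator $g$. Then $z_k=g_kg_1^{-1}$ is central, and $z_ko\to e$.

The center of $G$ is finitely generated, and a subgroup of finite index acts by translations on a flat
(\cite[II.7]{BH}). Therefore $z_k^{-1}o$ converges to an antipode $e'$ of $e$. The point $e'$ is fixed by $G$
because the $z_k$ are central.

The map $g\mapsto b_e(go)$ is a homomorphism and $\mu$ is symmetric, so $b_e(w_no)/n\to0$ almost surely.
By (\ref{track}) and (\ref{slope}), $\angle(e,\xi)=\pi/2$ for $\nu$-almost every $\xi$.
Hence $\angle(e,\cdot)\le\pi/2$ on $L$. The same holds for $e'$, and the lemma follows.
\end{proof}

\begin{Le}\label{ball}
Let $K\subset L$ be a minimal closed invariant set. There is $r<\pi/2$ such that, for each finite $A\subset K$,
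some $\eta\in L$ satisfies $\angle(\cdot,\eta)\ge\pi-r$ on $A$.
\end{Le}

\begin{proof}
The function $D(y)=\sup_{\eta\in L}\angle(y,\eta)$ is invariant and lower semicontinuous, so it is a
constant $\pi-s$ on $K$. If $s\ge\pi/2$, then $K$ has diameter at most $\pi/2$. Its circumcenter is then a
fixed point at distance less than $\pi/2$ from $K$, contrary to Lemma \ref{fixed}. So we can fix $r\in(s,\pi/2)$.

It suffices to show that for each $y\in K$ the open set $\{\eta\in L:\angle(y,\eta)>\pi-r\}$ is dense in $L$.
Suppose it misses a nonempty open set $V\subset L$. The number $\nu(w_n^{-1}V)$ is the conditional probability
of $\xi\in V$ given the first $n$ steps. By martingale convergence it tends to $1$ with positive probability.
So there are $g_k\in G$ with $\nu(g_kV)>1-2^{-k}$, and we may assume $g_ky\to y'\in K$.

Almost every $\eta$ lies in $g_kV$ for all large $k$, and thus satisfies $\angle(y',\eta)\le\pi-r$.
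By lower semicontinuity this holds for all $\eta\in L$. This contradicts $D(y')=\pi-s$.
\end{proof}

\noindent
{\bf Proof of Proposition \ref{exist}.}
Let $\mathcal E$ be the enveloping semigroup, that is, the closure of $G$ in $(\p X)^{\p X}$ with the product topology.
Its elements are $1$-Lipschitz for $\angle$, and $\mathcal Ey=\ol{Gy}$ for every $y$.
There is an idempotent $u\in\mathcal E$ such that $u\mathcal Eu$ is a group with identity $u$ (\cite[Chapter I]{Gl}).

Take $K$ and $r$ from Lemma \ref{ball} and put $\Delta=uK\subset K$. The group $u\mathcal Eu$ permutes $\Delta$,
and $u$ is the identity on $\Delta$. So $up\Delta=\Delta$ for every $p\in\mathcal E$.

Let $A\subset\Delta$ be finite. By Lemmas \ref{ball}, \ref{L} and \ref{pi}, there are $p\in\mathcal E$ and $\xi\in L$
with $pA\subset B(\xi,r)$. If $v$ is the inverse of $upu$ in $u\mathcal Eu$, then $A=vupA\subset B(vu\xi,r)$.
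Thus the compact balls $B(y,r)$, $y\in\Delta$, have the finite intersection property.
It follows that $\Delta$ has circumradius at most $r$, and so a unique circumcenter $z$.

For $p\in\mathcal E$ the map $up$ is $1$-Lipschitz and sends $\Delta$ onto $\Delta$. Hence $upz=z$.
So $u$ maps all of $M=\mathcal Ez$ to $z$. Since $u$ is a pointwise limit of elements of $G$, every finite subset of $M$
can be moved into any neighborhood of $z$. Since $Gz$ is dense in $M$, it can then be moved into any nonempty
open subset of $M$. Finally, $z$ is not fixed by $G$, by Lemma \ref{fixed}. So $M$ has more than one point. \qed

\section{Free Subgroups From One Pair of Antipodes}\label{whole}

In this section $G$ acts cocompactly on $X$, not necessarily properly, and $M\subset\p X$ is proximal.
Note that $M$ has no isolated point in the cone topology.

\begin{Th}\label{oneline}
Suppose some $z\in M$ has an antipode $\zeta\in\p X$ such that $z$ is isolated in $M\cap\Su(z,\zeta)$ for
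the Tits metric. Then $G$ contains a free group of rank two.
\end{Th}

Lemma \ref{rec} will give a sequence that contracts an open subset of $M$ to a point. The main problem is to
control the inverse sequence as well, and for this we use flats of maximal dimension.

\subsection{Ping-Pong on a Proximal Set}

\begin{Le}\label{junction}
Let $A,A'\subset M$ be finite, and let $U,U'\subset M$ be nonempty and open. Then some $h\in G$ satisfies
$hA\subset U$ and $h^{-1}A'\subset U'$.
\end{Le}

\begin{proof}
By proximality and compactness of $M^{|A'|}$, there is a finite set $T\subset G$ such that every subset of $M$
with $|A'|$ points lies in $tU'$ for some $t\in T$. Choose $h_0$ with $h_0TA\subset U$, and then $t\in T$
with $h_0^{-1}A'\subset tU'$. Take $h=h_0t$.
\end{proof}

\begin{Le}\label{very}
Suppose there are a nonempty open set $O\subset M$, a point $x\in M$ and a sequence $a_k\in G$ such that
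both $a_k$ and $a_k^{-1}$ converge to $x$ uniformly on compact subsets of $O$.
Then $G$ contains a free group of rank two.
\end{Le}

\begin{proof}
Fix $p\in O$ with $p\ne x$, and put $h_1=1$. Lemma \ref{junction} lets us choose $h_2,h_3,h_4$ successively so that
$$h_jx\in\bigcap_{i<j}h_iO\setminus\{p\},\qquad h_j^{-1}\{p,h_1x,\dots,h_{j-1}x\}\subset O.$$
At each step the intersection is open and contains $p$, so it also contains other points.

Choose compact neighborhoods $W_i$ of $h_ix$ in $M$ with $p\notin W_i$ and $W_i\subset h_jO$ for $j\ne i$.
For large $k$ the elements $c_j=h_ja_kh_j^{-1}$ and $c_j^{-1}$ map $\{p\}\cup\bigcup_{i\ne j}W_i$ into $W_j$.
Hence a nonempty word in the $c_j^{\pm1}$ moves $p$, provided adjacent letters have different indices.
Every nonempty reduced word in $c_1c_2$ and $c_3c_4$ is of this kind.
\end{proof}

\subsection{Antipodes of $M$}

Since $M$ is minimal, a point dual to one point of $M$ is dual to all of them.
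Let $N$ be the set of such points. It is closed and invariant.

\begin{Le}\label{N}
If $\zeta$ is an antipode of a point $z\in M$, then $N=\ol{G\zeta}$.
\end{Le}

\begin{proof}
By cocompactness there is a sequence going from $\zeta$ to some point $\xi$. By Lemma \ref{pi} it carries $z$ to $\xi$
in the limit. So $\xi\in M$, and $\zeta\in N$. Conversely, if $\eta\in N$, a sequence going from $z$ to $\eta$
carries $\zeta$ to $\eta$ in the limit.
\end{proof}

\subsection{Flats of Maximal Dimension}

Let $n$ be the maximal dimension of a flat in $X$. The group $G\times\R^n$ acts on the space of isometric embeddings
$f:\R^n\to X$, with the topology of locally uniform convergence. By cocompactness and Zorn's lemma there is a
minimal nonempty closed invariant set $\mathcal F$ of such embeddings.

We write $f(u)\in\p X$ for the point determined by $f$ and $u\in S^{n-1}$, and $|u,v|$ for the spherical distance.
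For fixed $u$, the condition $f(u)\in M$ is closed and invariant. Hence the closed set
$$\Sigma=\{u\in S^{n-1}:f(u)\in M\}$$
does not depend on $f\in\mathcal F$.

Given $f\in\mathcal F$ and $a\in S^{n-1}$, choose $g_k$ with $g_k^{-1}o$ at bounded distance from the point $f(ka)$ of $X$.
After passing to a subsequence, $g_kf(\cdot+ka)$ converges to some $f'\in\mathcal F$. Then
\begin{equation}\label{pull}
g_k\ \text{ goes from }\ f(a)\ \text{ to }\ f'(-a).
\end{equation}

\begin{Le}\label{fold}
For $y\in M$, $f\in\mathcal F$ and $u\in S^{n-1}$ there is $w\in\Sigma$ such that
$|w,u|=\angle(y,f(u))$, and $|w,v|\le\angle(y,f(v))$ for all $v\in S^{n-1}$.
\end{Le}

\begin{proof}
By Lemma \ref{extend}, $y$ has an antipode $f(a)$ with $|u,a|=\pi-\angle(y,f(u))$. Put $w=-a$.
The equality holds by construction, and the inequalities follow from the triangle inequality.
By (\ref{pull}) and Lemma \ref{pi} we have $g_ky\to f'(w)$, so $w\in\Sigma$.
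\end{proof}

In particular $\Sigma$ is nonempty. It has at least two points: if $\Sigma=\{u\}$, the lemma would give $M=\{f(u)\}$.

\subsection{Proof of Theorem \ref{oneline}}

Choose $\delta>0$ so that no point $y\in M\cap\Su(z,\zeta)$ has $0<\angle(y,z)<3\delta$.
By Lemma \ref{N}, Lemma \ref{rec} applies to $N$, $z$ and $\zeta$. Let $\eta\in N$ be a point it provides, and set
$$U=\{y\in M:\angle(y,\eta)>\pi-3\delta\}.$$
This set is open. It is nonempty, because $g_k^{-1}z\in U$ for the late terms of the sequence in
Lemma \ref{rec}(i). By Lemma \ref{rec}(ii) and the choice of $\delta$,
\begin{equation}\label{exact}
\angle(y,\eta)=\pi\quad\text{for all }y\in U.
\end{equation}

Let $z_1,z_2\in\Sigma$ be at maximal distance, and put $\sigma=\pi-|z_1,z_2|<\pi$.
Then $z_1$ is a nearest point of $\Sigma$ to $-z_2$, at distance $\sigma$. Put
$\epsilon=\frac12\min\{\sigma,\delta\}$ and $r=\sigma-\epsilon$. Let $v$ be the point of the shortest arc from $-z_2$ to $z_1$ with
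$$|v,-z_2|=\epsilon,\qquad|v,z_1|=r.$$
Then $z_1$ is the only point of $\Sigma$ within distance $r$ of $v$. This is trivial if $\sigma=0$.
If $\sigma>0$, it holds because $\epsilon>0$ and geodesics in a sphere do not branch.

Fix $f\in\mathcal F$. By (\ref{pull}) there is $f'\in\mathcal F$ such that $f(-v)$ is dual to $\xi'=f'(v)$.
Put $x=f'(z_1)$. We claim that
\begin{equation}\label{point}
M\cap B(\xi',r)=\{x\}.
\end{equation}
Indeed, for $y$ in the left side, Lemma \ref{fold} with $f'$ and $u=z_1$ gives $w\in\Sigma$ with $|w,v|\le r$ and
$|w,z_1|=\angle(y,x)$. The first condition forces $w=z_1$, and then the second forces $y=x$.

The point $f(-z_1)$ is an antipode of $f(z_1)\in M$. By Lemma \ref{N} there are $h_k\in G$ with $h_kf(-z_1)\to\eta$.
We may assume that $h_kf(-v)\to\eta'$ and $h_kf(z_2)\to y_0\in M$. Then
$$\angle(\eta,\eta')\le r,\qquad\angle(\eta',y_0)\le\epsilon,$$
and $\eta'$ is dual to $\xi'$. Let $q_k$ go from $\eta'$ to $\xi'$.

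By (\ref{exact}) we have $\angle(\cdot,\eta')\ge\pi-r$ on $U$. Lemma \ref{pi} and (\ref{point}) then show that
\begin{equation}\label{forward}
q_k\to x\quad\text{uniformly on compact subsets of }U.
\end{equation}
For the inverses, put
$$O=\{y\in M:\angle(y,\xi')>\pi-\delta\},\qquad C=M\cap B(\eta',\delta).$$
The set $O$ is open and contains $f'(z_2)$. The set $C$ is compact and contains $y_0$.
By Lemma \ref{pi}, $q_k^{-1}$ eventually maps each compact subset of $O$ into any given neighborhood of $C$.

By Lemma \ref{junction} there is $h\in G$ with $hy_0\in U$ and $h^{-1}y_0\in U$. By (\ref{exact}) both points are
antipodes of $\eta$. Since $C$ has angular diameter at most $2\delta$, it follows that $h^{\pm1}C\subset U$.
So $C$ has a compact neighborhood $C'$ in $M$ with $h^{\pm1}C'\subset U$.

Put $a_k=q_khq_k^{-1}$. For compact $A\subset O$ and large $k$ we have $a_k^{\pm1}A\subset q_k(h^{\pm1}C')$.
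By (\ref{forward}), both $a_k$ and $a_k^{-1}$ converge to $x$ uniformly on $A$. Lemma \ref{very} completes the proof. \qed

\subsection{Proof of Corollary \ref{separable}}

\begin{Le}\label{generic}
Each point $y\in M$ is an antipode of a residual set of points of $N$.
\end{Le}

\begin{proof}
For $\epsilon>0$ the set $\{\eta\in N:\angle(y,\eta)>\pi-\epsilon\}$ is open, and we show it is dense.
Let $\eta_1\in N$, and let $V$ be a neighborhood of $\eta_1$ in $\p X$. Decreasing $\epsilon$, we may assume that
$B(\eta_1,\epsilon)$ lies in the interior of $V$. Let $g_k$ go from a point $z\in M$ to $\eta_1$, and assume
$g_k^{-1}y\to y'\in M$.

By Lemmas \ref{extend} and \ref{N}, $z$ has an antipode $\zeta\in N$. By proximality some $g\in G$ moves both $z$ and $y'$
into the open set $\{\angle(\cdot,\zeta)>\pi-\epsilon\}$. Put $\eta_2=g^{-1}\zeta\in N$.
For large $k$, Lemma \ref{pi} gives $g_k\eta_2\in V$, and lower semicontinuity gives
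$\angle(y,g_k\eta_2)=\angle(g_k^{-1}y,\eta_2)>\pi-\epsilon$.
\end{proof}

Suppose $G$ is as in Corollary \ref{separable} and is not virtually abelian. Let $M$ be a proximal set, given by
Proposition \ref{exist}. By hypothesis there are $z\in M$ and $\delta>0$ such that $M\cap B(z,\delta)$ is separable
in the Tits metric. By Lemma \ref{generic}, some $\zeta\in N$ is an antipode of every point in a countable Tits-dense
subset of $M\cap B(z,\delta)$. It is then an antipode of every point of $M\cap B(z,\delta)$.
So $z$ is the only point of this set in $\Su(z,\zeta)$, and Theorem \ref{oneline} applies. \qed

\vspace{3mm}

To prove the Tits alternative in general it would suffice to rule out the set $L$ of Theorem \ref{main}.
We have not been able to do this.

\end{document}
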